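\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}

\newcommand{\up}{\upharpoonright}
\newcommand{\ra}{\rightarrow}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dom}{dom}

\begin{document}
\title{Ramsey-type fragments of Martin's axiom in Suslin extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that forcing with a coherent Suslin tree, or with any nowhere rigid Suslin tree, adds a ccc coloring of pairs with no uncountable homogeneous set. So $\mc{K}_2$ is false in every model of PFA$(S)[S]$, which answers questions of Larson and Todorcevic and of Peng and Wu. In the same extensions there is an Aronszajn line with no Countryman suborder, and every basis for the uncountable linear orders has size at least $2^{\omega_1}$.
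\end{abstract}

\maketitle

\section{Introduction}

Since the work of Todorcevic and Velickovic \cite{TV}, Martin's axiom for $\omega_1$ dense sets has been studied as a statement of Ramsey theory. Call a coloring $c:[\omega_1]^n\ra 2$ \emph{ccc} if $c^{-1}\{0\}$ is uncountable and, among uncountably many finite 0-homogeneous sets, one can always find two with 0-homogeneous union. Each dimension $n\geq 2$ gives two fragments of MA$_{\omega_1}$.
\begin{itemize}
\item $\ms{K}_n$: in a ccc poset, each uncountable set has an uncountable $n$-linked subset.
\item $\mc{K}_n$: each ccc coloring of $[\omega_1]^n$ has an uncountable 0-homogeneous set.
\end{itemize}
Peng \cite{Peng} proved that $\ms{K}_3$ is equivalent to MA$_{\omega_1}$ and that $\mc{K}_2$ is strictly weaker. In his model of $\mc{K}_2$, Martin's axiom still holds for all posets with property K. So the model does not tell whether $\mc{K}_2$ can coexist with weak forms of the Continuum Hypothesis such as $\mathfrak{t}=\omega_1$.

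The standard candidates for such a coexistence are due to Larson and Todorcevic \cite{LT2001, LT2002}. One fixes a coherent Suslin tree $S$, makes the universe satisfy a forcing axiom for the posets that preserve $S$, and then forces with $S$. Depending on the axiom, the result is called a model of MA$_{\omega_1}(S)[S]$ or of PFA$(S)[S]$. These models satisfy $\mathfrak{t}=\omega_1$ \cite{Farah}. They also satisfy $\mc{K}_2$ for the colorings with a rectangular form of the ccc, and this led to the solution of Kat\v{e}tov's problem in \cite{LT2002}.

\subsection{$\mc{K}_2$ after forcing with a Suslin tree}

Larson and Todorcevic asked whether their construction gives all of $\mc{K}_2$. Peng and Wu \cite{PW} built, by iterated forcing, one model of MA$_{\omega_1}(S)[S]$ where $\mc{K}_2$ fails. Peng \cite{PengCH} later obtained the same conclusion for ccc iterations over a ground model with a thin Kurepa family. Neither result excludes a better choice of the model, and Peng and Wu showed that PFA$(S)$ destroys the structure behind their example. They asked:
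\begin{itemize}
\item Does PFA$(S)[S]$ imply $\mc{K}_2$?
\end{itemize}

We show that no choice of the ground model works. The only property of the tree that we use is a weak form of homogeneity. Say that a Suslin tree with Boolean completion $\bb$ is \emph{nowhere rigid} if $\bb\up b$ has a nontrivial automorphism for every nonzero $b\in\bb$. All coherent Suslin trees and all homogeneous Suslin trees are nowhere rigid (see Section 2).

For $c:[\omega_1]^2\ra k$ and $I\subseteq k$, let $\mc{H}^c_I$ be the poset of finite $p\subseteq\omega_1$ with $c[[p]^2]\subseteq I$, ordered by reverse inclusion.

\begin{thm}\label{thm coloring}
Suppose $S$ is a nowhere rigid Suslin tree, $G$ is $S$-generic over $V$ and $2\leq k<\omega$. In $V[G]$ there is $c:[\omega_1]^2\ra k$ with the following properties.
\begin{enumerate}[(i)]
\item $c$ takes all $k$ values on every uncountable set.
\item For $m\geq 1$ and $I_0,\dots,I_{m-1}\subseteq k$, the product $\prod_{j<m}\mc{H}^c_{I_j}$ is ccc iff $\bigcap_{j<m}I_j\neq\emptyset$.
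\end{enumerate}
In particular, $\mc{K}_2$ fails in $V[G]$.
\end{thm}

\begin{cor}\label{cor PFAS}
For coherent $S$, each of {\rm MA}$_{\omega_1}(S)[S]$ and {\rm PFA}$(S)[S]$ implies the negation of $\mc{K}_2$.
\end{cor}

Theorem \ref{thm coloring} also applies to the Suslin extension of the $\mathbb{P}_{\max}$ variation considered in \cite{LT2001}.

The proof has three steps.
\begin{enumerate}[($\bigstar$1)]
\item (Todorcevic \cite{Lipschitz}) A coherent Aronszajn tree $T$ without Suslin subtrees induces a uniform filter $\mc{U}(T)$ on $\omega_1$. A set which this filter does not decide induces a counterexample to $\mc{K}_2$.
\item A nowhere rigid Suslin tree adds a set $x\subseteq\omega_1$ such that each finite change of $x$ is produced by an automorphism of the forcing. A given condition is moved by only countably many of the single changes.
\item A parity function applied to the initial segments of $x$ gives a set $A\subseteq\omega_1$. One change of $x$ replaces a tail of $A$ by its complement and leaves $\mc{U}(T)$ as it was. So $\mc{U}(T)$ does not decide $A$.
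\end{enumerate}

Step ($\bigstar$1) is the argument by which Todorcevic showed that $\mc{U}(T)$ is an ultrafilter if the ccc is productive (see also \cite{BMS}). Step ($\bigstar$3) is a relative of Feferman's proof \cite{Feferman} that Cohen extensions have no definable nonprincipal ultrafilter on $\omega$. The idea of exchanging two colors by changing one coordinate of the generic branch, together with a parity count, occurs in \cite[Section 4]{PW}. There the pairs on which the colors get exchanged have to be preserved through an iteration. Here they are supplied in ZFC by the fact that $\mc{U}(T)$ is a filter.

\subsection{Uncountable linear orders}

An \emph{Aronszajn line} is an uncountable linear order containing no copy of $\omega_1$, of its reverse, or of an uncountable set of reals. An uncountable linear order is \emph{Countryman} if its square is a union of countably many chains, and \emph{minimal} if it embeds into each of its uncountable suborders. A \emph{basis} is a class of uncountable linear orders such that every uncountable linear order contains a copy of one of them.

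Moore \cite{Moore} proved from PFA that every Aronszajn line has a Countryman suborder, and hence that there is a basis with five elements. Both conclusions fail under PFA$(S)[S]$.

\begin{thm}\label{thm lines}
Suppose $S$ is a nowhere rigid Suslin tree and $G$ is $S$-generic over $V$. The following statements hold in $V[G]$.
\begin{enumerate}[(i)]
\item There are $2^{\omega_1}$ Aronszajn lines no two of which have isomorphic or reverse isomorphic uncountable suborders. So every basis has size at least $2^{\omega_1}$.
\item There is an Aronszajn line none of whose uncountable suborders is Countryman or minimal.
\end{enumerate}
\end{thm}

For specially built models of MA$_{\omega_1}$ in which the structure theory of Aronszajn lines fails, see Abraham and Shelah \cite{AS} and Moore and Todorcevic \cite{MT}.

For arbitrary Suslin trees, the two theorems take the following form.

\begin{cor}\label{cor rigid}
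Suppose $\bb$ is the completion of a Suslin tree and $G\subseteq\bb$ is generic. Suppose that in $V[G]$ either $\mc{K}_2$ holds or every Aronszajn line has a Countryman suborder. Then $\bb\up b$ is rigid for some $b\in G$.
\end{cor}

\subsection{Contents and organization}

Section 2 fixes notation and gives a proof of ($\bigstar$1). Section 3 constructs the automorphisms of ($\bigstar$2). Section 4 carries out ($\bigstar$3) and proves Theorem \ref{thm coloring}. Section 5 proves Theorem \ref{thm lines} and Corollary \ref{cor rigid}.

We do not determine the exact strength of $\mc{K}_2$, and we do not settle the question in \cite{Peng} whether $\mc{K}_3$ implies MA$_{\omega_1}$. Section 6 lists the questions left open by our method.

\section{Preliminary}

Functions are identified with their graphs, and $\sd$ denotes symmetric difference. For $\subseteq$-incomparable $u,v\in\omega^{<\omega_1}$,
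\[\Delta(u,v)=\min\{\xi: u(\xi)\neq v(\xi)\}.\]
For an antichain $X\subseteq\omega^{<\omega_1}$, let $\Delta(X)=\{\Delta(u,v): u\neq v\text{ in }X\}$.

\subsection{Suslin trees}

Every node of a Suslin tree is assumed to have uncountably many extensions. We identify nodes with their images in the Boolean completion $\bb$, and a generic branch with the generic filter on $\bb$ that it generates. Recall that $\bb$ is ccc and $\omega$-distributive. So forcing with the tree preserves cardinals and adds no countable set of ordinals.

In PFA$(S)$ the tree $S$ is a Suslin subtree of $2^{<\omega_1}$ or $\omega^{<\omega_1}$ which is closed under finite changes and \emph{coherent}: two nodes of equal height differ at finitely many places. For nodes $s_0,s_1$ of equal height, $s_0{}^\smallfrown t\mapsto s_1{}^\smallfrown t$ is then an isomorphism between the cones above them. Any Suslin tree in which cones above nodes of equal height are isomorphic is nowhere rigid, because above a given node we can exchange two such cones.

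Closure under finite changes is not essential. By \cite[Section 2]{PengCH}, for every coherent Suslin tree $S\subseteq 2^{<\omega_1}$ there is a club of levels on which the above maps are defined and are isomorphisms.

\subsection{A coherent Aronszajn tree}

Fix a sequence $\langle e_\beta:\beta<\omega_1\rangle$ of one-to-one functions $e_\beta:\beta\ra\omega$ such that $e_\beta\up\alpha$ and $e_\alpha$ differ at finitely many places whenever $\alpha<\beta$. Such a sequence exists in ZFC (see, e.g., \cite[Section 2]{Peng}). Let
\[T=\{e_\beta\up\xi:\xi\leq\beta<\omega_1\}.\]
By coherence, each level $T_\gamma$ is countable. Since the nodes are one-to-one, $T$ has no uncountable chain. These facts persist in every outer model with the same $\omega_1$, so all results of this subsection hold for the same $T$ in such models. The results are essentially from \cite{Lipschitz}.

\begin{lem}\label{lem antichain}
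Every uncountable $Y\subseteq T$ contains an uncountable antichain.
\end{lem}
\begin{proof}
View $(Y,\subseteq)$ as a tree. We may assume that its levels are countable. Then the set $Y'$ of nodes on its successor levels is uncountable. For $s\in Y'$, let $s^-$ be the immediate predecessor of $s$ in $Y$ and let $n(s)=s(\dom s^-)$.

If $s\subsetneq t$ are in $Y'$, then $\dom s^-<\dom s\leq \dom t^-$. Since $t$ is one-to-one, $n(s)\neq n(t)$. So every fiber of $n$ is an antichain, and one fiber is uncountable.
\end{proof}

For the rest of the paper, fix in the ground model an uncountable antichain $L\subseteq T$.

\begin{defn}
Suppose $1\leq n<\omega$, $\Gamma\subseteq\omega_1$ is uncountable and $a_\nu\in L^n$ for $\nu\in\Gamma$. The sequence $\langle a_\nu:\nu\in\Gamma\rangle$ is \emph{injective} if $\nu\mapsto a_\nu(i)$ is one-to-one for each $i<n$. It is \emph{uniform with stems} $r_0,\dots,r_{n-1}\in T_\gamma$ if it is injective and the following hold.
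\begin{enumerate}[{\rm (U1)}]
\item $r_i\subseteq a_\nu(i)$ for all $\nu\in\Gamma$ and $i<n$.
\item For $\nu\neq\mu$ in $\Gamma$, the ordinal $\xi(\nu,\mu)=\Delta(a_\nu(i),a_\mu(i))$ does not depend on $i$.
\item For $\nu\neq\mu$ in $\Gamma$, the function $a_\nu(i)\up[\gamma,\xi(\nu,\mu)]$ does not depend on $i$.
\end{enumerate}
\end{defn}

For a uniform sequence, $\nu\neq\mu$ and $i,j<n$, we have $\xi(\nu,\mu)\geq\gamma$ and
\begin{equation}\label{eq cross}
\Delta(a_\nu(i),a_\mu(j))=
\begin{cases}
\xi(\nu,\mu)&\text{if }r_i=r_j,\\
\Delta(a_\nu(i),a_\nu(j))&\text{if }r_i\neq r_j.
\end{cases}
\end{equation}
In the first case $a_\mu(i)$ and $a_\mu(j)$ agree on $\xi(\nu,\mu)+1$. In the second case both sides equal $\Delta(r_i,r_j)$.

\begin{lem}\label{lem uniform}
For every $\gamma_0<\omega_1$, every injective sequence has an uncountable subsequence which is uniform with stems on some level $\gamma\geq\gamma_0$.
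\end{lem}
\begin{proof}
Let $\langle a_\nu:\nu\in\Gamma\rangle$ be injective. Since the levels of $T$ are countable, we can choose distinct indices $\nu(\delta)\in\Gamma$, for limit $\delta\in(\gamma_0,\omega_1)$, such that every coordinate of $a_{\nu(\delta)}$ has height at least $\delta$. By coherence, there is $\gamma_\delta\in[\gamma_0,\delta)$ such that these coordinates agree on $[\gamma_\delta,\delta)$.

By the Pressing Down Lemma, find a stationary $\Sigma$, an ordinal $\gamma$ and $r_0,\dots,r_{n-1}\in T_\gamma$ such that $\gamma_\delta=\gamma$ and $a_{\nu(\delta)}(i)\up\gamma=r_i$ for all $\delta\in\Sigma$ and $i<n$. Let $t_\delta=a_{\nu(\delta)}(0)\up\delta$. Then
\[a_{\nu(\delta)}(i)\up\delta=r_i\cup (t_\delta\up[\gamma,\delta))\quad\text{for }\delta\in\Sigma\text{ and }i<n.\]
By Lemma \ref{lem antichain}, there is an uncountable $\Sigma'\subseteq\Sigma$ on which the $t_\delta$'s are pairwise incomparable. For $\delta<\varepsilon$ in $\Sigma'$ we have $\gamma\leq\Delta(t_\delta,t_\varepsilon)<\delta$. So the displayed equality gives (U2) and (U3), with $\xi(\nu(\delta),\nu(\varepsilon))=\Delta(t_\delta,t_\varepsilon)$.
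\end{proof}

\begin{lem}\label{lem filter}
If $X_0,\dots,X_{n-1}$ are uncountable subsets of $L$, then $\bigcap_{i<n}\Delta(X_i)$ is unbounded in $\omega_1$.
\end{lem}
\begin{proof}
Fix $\gamma_0<\omega_1$. Apply Lemma \ref{lem uniform} to $\gamma_0$ and an injective sequence whose $i$th coordinates lie in $X_i$. Every resulting $\xi(\nu,\mu)$ is at least $\gamma_0$ and lies in the intersection.
\end{proof}

So the sets $\Delta(X)$, for uncountable $X\subseteq L$, generate a uniform filter on $\omega_1$. This is the form of Todorcevic's $\mc{U}(T)$ that we use.

\begin{defn}
A set $A\subseteq\omega_1$ is \emph{positive} if $A\cap\Delta(X)\neq\emptyset$ for every uncountable $X\subseteq L$. Let $\mc{P}_A$ be the poset of finite $p\subseteq L$ with $\Delta(p)\subseteq A$, ordered by reverse inclusion.
\end{defn}

\begin{lem}\label{lem ccc}
For $m\geq 1$ and $A_0,\dots,A_{m-1}\subseteq\omega_1$, the product $\prod_{j<m}\mc{P}_{A_j}$ is ccc iff $A=\bigcap_{j<m}A_j$ is positive.
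\end{lem}
\begin{proof}
If $X\subseteq L$ is uncountable and $\Delta(X)\cap A=\emptyset$, then the conditions $(\{u\},\dots,\{u\})$ for $u\in X$ form an uncountable antichain.

Now assume that $A$ is positive, and fix distinct conditions $\langle p^j_\nu:j<m\rangle$ for $\nu<\omega_1$. Find an uncountable $\Gamma$ such that for each $j$, the sets $p^j_\nu$ for $\nu\in\Gamma$ have the same size and form a $\Delta$-system with root $\overline{p}^j$. Let $a_\nu$ list the elements of $p^0_\nu\setminus\overline{p}^0$, then those of $p^1_\nu\setminus\overline{p}^1$, and so on. The tuples $a_\nu$ are nonempty and form an injective sequence. By Lemma \ref{lem uniform}, we may assume that the sequence is uniform.

Apply positivity to $\{a_\nu(0):\nu\in\Gamma\}$ to get $\nu\neq\mu$ with $\xi(\nu,\mu)\in A$. Fix $j<m$, $u\in p^j_\nu\setminus\overline{p}^j$ and $v\in p^j_\mu\setminus\overline{p}^j$. By \eqref{eq cross},
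\[\Delta(u,v)\in\{\xi(\nu,\mu)\}\cup\Delta(p^j_\nu)\subseteq A_j.\]
Every other pair from $p^j_\nu\cup p^j_\mu$ is contained in $p^j_\nu$ or in $p^j_\mu$. So $p^j_\nu\cup p^j_\mu\in\mc{P}_{A_j}$ for all $j<m$, and the two conditions are compatible.
\end{proof}

\section{Constructing automorphisms from a nowhere rigid tree}

From now on, $S$ is a nowhere rigid Suslin tree and $\bb$ is its completion. This section takes place in the ground model.

\begin{prop}\label{prop flips}
There are automorphisms $\sigma_\eta$ of $\bb$ and elements $d_\eta\in\bb$, for $\eta<\omega_1$, with the following properties.
\begin{enumerate}[{\rm (F1)}]
\item The $\sigma_\eta$'s commute with each other, and each $\sigma_\eta^2$ is the identity.
\item $\sigma_\eta(d_\eta)=-d_\eta$, and $\sigma_\eta(d_\zeta)=d_\zeta$ for $\zeta\neq\eta$.
\item For every $s\in S$, $\sigma_\eta(s)=s$ for all but countably many $\eta$.
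\end{enumerate}
\end{prop}

If $S\subseteq2^{<\omega_1}$ is closed under finite changes, the proposition is immediate. Let $\sigma_\eta$ change the $\eta$th bit, and let $d_\eta$ be the Boolean value of ``the $\eta$th bit of the generic branch is 1''. For the general case we first cut each factor of $\bb$ into two isomorphic halves.

\begin{lem}\label{lem halves}
For every nonzero $a\in\bb$, there are $h\leq a$ and an automorphism $\tau$ of $\bb\up a$ such that $\tau^2$ is the identity and $\tau(h)=a-h$.
\end{lem}
\begin{proof}
Fix a nonzero $b\leq a$ and a nontrivial automorphism $\pi$ of $\bb\up b$. Choose $w\leq b$ with $\pi(w)\neq w$. Replacing $w$ by $b-w$ if necessary, we may assume that $b_0=w-\pi(w)$ is nonzero. Then $b_1=\pi(b_0)\leq\pi(w)$ is disjoint from $b_0$, and $\bb\up b_0\cong\bb\up b_1$.

Take a maximal family of pairs $(b^j_0,b^j_1)$ such that $\bb\up b^j_0\cong\bb\up b^j_1$ and the elements $b^j_i$ are nonzero, below $a$ and pairwise disjoint. By the previous paragraph, their join is $a$. So $\bb\up a$ is the product of the algebras $\bb\up b^j_i$. Let $\tau$ exchange the two factors of each pair by an isomorphism and its inverse, and let $h=\bigvee_j b^j_0$.
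\end{proof}

\begin{proof}[Proof of Proposition \ref{prop flips}.]
Enumerate $S$ as $\{s_\zeta:\zeta<\omega_1\}$. We construct $\sigma_\eta$ and $d_\eta$ by induction on $\eta$, so that $\sigma_\eta(s_\zeta)=s_\zeta$ for all $\zeta<\eta$. This will give (F3).

Suppose $\sigma_\zeta$ and $d_\zeta$ are defined for $\zeta<\eta$ and satisfy (F1) and (F2). For finite $E\subseteq\eta$, let $\sigma_E$ be the composition of the $\sigma_\zeta$ with $\zeta\in E$. Then $\sigma_E\sigma_F=\sigma_{E\sd F}$. The set
\[W=\{\sigma_E(s_\zeta),\ \sigma_E(d_\zeta): E\in[\eta]^{<\omega},\ \zeta<\eta\}\]
is countable and is permuted by every $\sigma_E$. Let $M$ be the collection of nonzero meets $\bigwedge_{w\in W}\pm w$, over all choices of signs. By $\omega$-distributivity, $M$ is a maximal antichain. Every element of $W$ is a join of elements of $M$, and every $\sigma_E$ permutes $M$.

If $\zeta\in E$, then $\sigma_E(d_\zeta)=-d_\zeta$. Since each $a\in M$ is below $d_\zeta$ or below $-d_\zeta$, it follows that $\sigma_E(a)\neq a$. So the group $([\eta]^{<\omega},\sd)$ acts freely on $M$. Let $M_0$ contain exactly one element of each orbit. Then every element of $M$ is $\sigma_E(a)$ for a unique pair $(E,a)\in[\eta]^{<\omega}\times M_0$.

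For $a\in M_0$, choose $h_a$ and $\tau_a$ by Lemma \ref{lem halves}. Since $\bb$ is the product of the algebras $\bb\up\sigma_E(a)$, there is a unique automorphism $\sigma_\eta$ of $\bb$ such that
\[\sigma_\eta(\sigma_E(w))=\sigma_E(\tau_a(w))\quad\text{for }E\in[\eta]^{<\omega},\ a\in M_0\text{ and }w\leq a.\]
Let
\[d_\eta=\bigvee\{\sigma_E(h_a):E\in[\eta]^{<\omega},\ a\in M_0\}.\]

We check the requirements. Clearly $\sigma_\eta^2$ is the identity. For $F\in[\eta]^{<\omega}$, both $\sigma_F\sigma_\eta$ and $\sigma_\eta\sigma_F$ send $\sigma_E(w)$ to $\sigma_{E\sd F}(\tau_a(w))$. So (F1) holds. Each $\sigma_F$ permutes the terms in the definition of $d_\eta$ and hence fixes $d_\eta$. Also,
\[\sigma_\eta(d_\eta)=\bigvee\{\sigma_E(a-h_a):E\in[\eta]^{<\omega},\ a\in M_0\}=-d_\eta.\]
Finally, $\sigma_\eta$ fixes every element of $M$ and hence every element of $W$. In particular, it fixes $d_\zeta$ and $s_\zeta$ for $\zeta<\eta$. So (F2) holds and the induction continues.
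\end{proof}

\section{$\mc{K}_2$ fails in the Suslin extension}

Fix $\sigma_\eta$ and $d_\eta$ as in Proposition \ref{prop flips}. For finite $E\subseteq\omega_1$, let $\sigma_E$ again be the composition of the $\sigma_\eta$ with $\eta\in E$.

\subsection{Parity functions}

For a $V$-generic filter $G\subseteq\bb$ and a finite $E\subseteq\omega_1$, let
\[x^G=\{\eta<\omega_1:d_\eta\in G\}\quad\text{and}\quad G^E=\sigma_E[G].\]
Since $\sigma_E\in V$, the filter $G^E$ is $V$-generic and $V[G^E]=V[G]$. By (F1) and (F2),
\[x^{G^E}=x^G\sd E.\]

In $V$, choose a representative from each class of countable subsets of $\omega_1$ modulo finite, and let $R(y)$ be the representative of the class of $y$. For $\xi<\omega_1$ the set $x^G\cap\xi$ is in $V$. So we may define the finite set
\[D^G_\xi=(x^G\cap\xi)\sd R(x^G\cap\xi).\]
A finite change does not affect the representative. Hence $D^{G^E}_\xi=D^G_\xi\sd E$ whenever $E\subseteq\xi$.

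\begin{defn}
For $Z\subseteq\omega_1$ in $V$, define $\chi^G_Z:\omega_1\ra2$ by
\[\chi^G_Z(\xi)=|D^G_\xi\cap Z|\bmod 2.\]
We omit the superscript when $G$ is fixed.
\end{defn}

With addition modulo 2, we have
\begin{equation}\label{eq additive}
\chi^G_Z+\chi^G_{Z'}=\chi^G_{Z\sd Z'}
\end{equation}
and
\begin{equation}\label{eq shift}
\chi^{G^E}_Z(\xi)=\chi^G_Z(\xi)+|E\cap Z|\quad\text{whenever }E\subseteq\xi.
\end{equation}

The next proposition is the main point of the paper. Positivity in its statement refers to all uncountable subsets of $L$ in $V[G]$.

\begin{prop}\label{prop positive}
Suppose $m\geq1$, $Z_0,\dots,Z_{m-1}\in V$ are pairwise disjoint uncountable subsets of $\omega_1$, and $h\in2^m$. Then for every $V$-generic $G\subseteq\bb$, the set
\[A^G=\{\xi<\omega_1:\chi^G_{Z_j}(\xi)=h(j)\text{ for all }j<m\}\]
is positive in $V[G]$.
\end{prop}
\begin{proof}
Let $\dot{A}$ be a name which every generic filter $H$ interprets as $A^H$. Suppose that $A^G$ is not positive in $V[G]$. Fix $s\in S\cap G$ such that
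\[s\Vdash\text{there is an uncountable }X\subseteq\check{L}\text{ with }\Delta(X)\cap\dot{A}=\emptyset.\]

By (F3), choose $\eta_j\in Z_j$ with $\sigma_{\eta_j}(s)=s$ for each $j<m$. For $g\in2^m$, let
\[E_g=\{\eta_j:g(j)=1\}\quad\text{and}\quad G_g=G^{E_g}.\]
Each $G_g$ is a generic filter containing $s$, and $V[G_g]=V[G]$. So for every $g\in2^m$ there is an uncountable $X_g\subseteq L$ in $V[G]$ such that
\[\Delta(X_g)\cap A^{G_g}=\emptyset.\]

These finitely many sets lie in the same model. Applying Lemma \ref{lem filter} in $V[G]$, we find $\xi\in\bigcap_{g\in2^m}\Delta(X_g)$ above all the $\eta_j$'s. Define $g\in2^m$ by
\[g(j)=h(j)+\chi^G_{Z_j}(\xi).\]
Since the $Z_j$'s are disjoint, $|E_g\cap Z_j|=g(j)$. By \eqref{eq shift}, $\chi^{G_g}_{Z_j}(\xi)=h(j)$ for all $j<m$. So $\xi\in\Delta(X_g)\cap A^{G_g}$, which contradicts the choice of $X_g$.
\end{proof}

The case $m=1$ reads as follows.

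\begin{cor}\label{cor split}
If $Z\in V$ is an uncountable subset of $\omega_1$ and $X\in V[G]$ is an uncountable subset of $L$, then $\chi_Z$ takes both values on $\Delta(X)$.
\end{cor}

\subsection{Proof of Theorem \ref{thm coloring}}

Choose $m$ and a surjection $\varphi:2^m\ra k$. In $V$, choose pairwise disjoint uncountable sets $Z_0,\dots,Z_{m-1}\subseteq\omega_1$. In $V[G]$, define $f:\omega_1\ra k$ and $c:[L]^2\ra k$ by
\[f(\xi)=\varphi(\langle\chi_{Z_j}(\xi):j<m\rangle)\quad\text{and}\quad c(\{u,v\})=f(\Delta(u,v)).\]
Since $|L|=\omega_1$, we may regard $c$ as a coloring of $[\omega_1]^2$.

By Proposition \ref{prop positive}, every fiber of $f$ is positive. This is exactly (i). It also shows that for $I\subseteq k$, the set $f^{-1}[I]$ is positive iff $I\neq\emptyset$. Since $\mc{H}^c_I=\mc{P}_{f^{-1}[I]}$, statement (ii) follows from Lemma \ref{lem ccc}.

Finally let $k=2$. By (i), $c^{-1}\{0\}$ is uncountable and $c$ has no uncountable homogeneous set. By (ii), $\mc{H}^c_{\{0\}}$ is ccc. So $c$ witnesses the failure of $\mc{K}_2$. This proves Theorem \ref{thm coloring}, and with it Corollary \ref{cor PFAS}.\qed
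\medskip

\textbf{Remark.} By (ii), all finite powers of $\mc{H}^c_{\{0\}}$ are ccc. So $\mc{K}_2$ fails even for powerfully ccc colorings. Moreover, for $k=n+1$, the disjoint sum of the posets $\mc{H}^c_{k\setminus\{i\}}$ for $i<k$ has a ccc $n$th power, while its $(n+1)$st power is not ccc.

\section{Aronszajn lines in the Suslin extension}

Work in $V[G]$. For $K:T\ra2$ and $u\neq v$ in $L$ with $\xi=\Delta(u,v)$, let $u<_Kv$ iff
\[(K(u\up\xi)=0\wedge u(\xi)<v(\xi))\ \vee\ (K(u\up\xi)=1\wedge u(\xi)>v(\xi)).\]
This is the lexicographic order in which the immediate successors of $t$ are reversed when $K(t)=1$. Recall that a lexicographic ordering of an Aronszajn tree is an Aronszajn line (see \cite[Section 5]{Trees}). So each $(L,<_K)$ is an Aronszajn line.

Suppose $\langle(u_\nu,v_\nu):\nu\in\Gamma\rangle$ is a uniform sequence of pairs, $\nu\neq\mu$ and $\xi=\xi(\nu,\mu)$. By (U3), $u_\nu(\xi)=v_\nu(\xi)$ and $u_\mu(\xi)=v_\mu(\xi)$. So for all $K,K':T\ra2$,
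\begin{equation}\label{eq order}
(u_\nu<_Ku_\mu\leftrightarrow v_\nu<_{K'}v_\mu)\quad\text{iff}\quad K(u_\nu\up\xi)+K'(v_\nu\up\xi)=0.
\end{equation}
The graph of an uncountable partial injection from $L$ to $L$ can be enumerated as an injective sequence of pairs. So Lemma \ref{lem uniform} applies to it. Below, \emph{monotone} means strictly increasing or strictly decreasing.

\begin{proof}[Proof of Theorem \ref{thm lines} (i).]
For $Z\subseteq\omega_1$ in $V$, let $K_Z(t)=\chi_Z(\dom t)$ and $L_Z=(L,<_{K_Z})$.
\medskip

\textbf{Claim.} If $Z\sd Z'$ is uncountable, then no uncountable partial map from $L_Z$ to $L_{Z'}$ is monotone.
\begin{proof}[Proof of Claim.]
Given an uncountable partial injection, choose a uniform sequence $\langle(u_\nu,v_\nu):\nu\in\Gamma\rangle$ in its graph. For $\xi=\xi(\nu,\mu)$, \eqref{eq additive} gives
\[K_Z(u_\nu\up\xi)+K_{Z'}(v_\nu\up\xi)=\chi_{Z\sd Z'}(\xi).\]
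By Corollary \ref{cor split} for $X=\{u_\nu:\nu\in\Gamma\}$, both values occur as $\nu$ and $\mu$ vary. By \eqref{eq order}, the map preserves the order of one pair and reverses the order of another.
\end{proof}

In $V$, partition $\omega_1$ into $\omega_1$ uncountable pieces, and let $Z$ range over the unions of pieces that are in $V$. Any two such unions have uncountable symmetric difference, so the claim applies to $(2^{\omega_1})^V$ many lines. Since $S$ is ccc and has size $\omega_1$, counting nice names shows that $(2^{\omega_1})^{V[G]}=(2^{\omega_1})^V$. No uncountable linear order embeds into two of these lines, which gives the bound on the size of a basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm lines} (ii).]
In $V$, partition $\omega_1$ into uncountable sets $Y_w$ for $w\in\omega_1\times\omega$. For $y\subseteq\omega_1\times\omega$ in $V$, let $Z(y)=\bigcup_{w\in y}Y_w$. Then $Z(y)\sd Z(y')=Z(y\sd y')$. Each $t\in T$ is a subset of $\omega_1\times\omega$ that belongs to $V$, so we may define
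\[K(t)=\chi_{Z(t)}(\dom t).\]
We show that $(L,<_K)$ is as desired. For $X\subseteq L$ and $t\in T$, let $X[t]=\{u\in X:t\subseteq u\}$.
\medskip

\textbf{Claim.} If $t_0,t_1\in T$ are incomparable, then no uncountable partial map from $L[t_0]$ to $L[t_1]$ is $<_K$-monotone.
\begin{proof}[Proof of Claim.]
Given an uncountable partial injection, choose a uniform sequence $\langle(u_\nu,v_\nu):\nu\in\Gamma\rangle$ in its graph whose stems $r_0,r_1$ lie on a level above the heights of $t_0$ and $t_1$. Then $t_i\subseteq r_i$, so $r_0\neq r_1$. Hence $Z=Z(r_0\sd r_1)$ is an uncountable set in $V$.

For $\xi=\xi(\nu,\mu)$, (U1) and (U3) give $(u_\nu\up\xi)\sd(v_\nu\up\xi)=r_0\sd r_1$. By \eqref{eq additive},
\[K(u_\nu\up\xi)+K(v_\nu\up\xi)=\chi_Z(\xi).\]
By Corollary \ref{cor split} and \eqref{eq order}, the map is not monotone.
\end{proof}

Fix an uncountable $X\subseteq L$. The set of $t\in T$ with $X[t]$ uncountable meets every level of $T$, since the levels are countable. It is not a chain, so it contains incomparable nodes $t_0$ and $t_1$.

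Suppose $X$ is Countryman. Then the graph of a bijection from $X[t_0]$ to $X[t_1]$ contains an uncountable chain of $X\times X$. This chain is a strictly increasing map, which contradicts the claim.

Suppose $X$ is minimal. Then $X$ embeds into $X[t_1]$, and the restriction of the embedding to $X[t_0]$ contradicts the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor rigid}.]
Here the tree is arbitrary. If $\bb\up b$ is rigid and $0<b'\leq b$, then $\bb\up b'$ is rigid. So for densely many nodes $s$, either $\bb\up s$ is rigid or the cone above $s$ is a nowhere rigid Suslin tree. Choose such an $s$ in $G$. Then $V[G]$ is a generic extension by the cone above $s$, and Theorems \ref{thm coloring} and \ref{thm lines} exclude the second alternative.
\end{proof}

\section{Closing remarks}

By Corollary \ref{cor rigid}, the method of Larson and Todorcevic can produce a model of $\mc{K}_2$ only from a rigid tree. Our proof needs several generic branches in one extension, so it says nothing about that case.

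\begin{question}
Can $\mc{K}_2$ hold after forcing with a Suslin tree whose completion is rigid?
\end{question}

A positive answer would show that $\mc{K}_2$ is consistent with $\mathfrak{t}=\omega_1$.

The questions in \cite{PW} and \cite{PengCH} also concern colorings that take a prescribed constant value on $a\times b$ for two members $a,b$ of any uncountable disjoint family of finite sets. The coloring in Theorem \ref{thm coloring} does not have this property. By \eqref{eq cross}, the color of two nodes with different stems is determined by the stems. So the following part of those questions is not answered here.

\begin{question}[\cite{PengCH}]
Does {\rm PFA}$(S)[S]$ refute $\mathrm{Pr}_1(\omega_1,2,\omega)$?
\end{question}

\end{document}
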